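# Soliton resolution and the universal blow-up law for the Keller–Segel equation on the Euclidean and hyperbolic planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional parabolic–elliptic Keller–Segel equation with arbitrary nonnegative $L^1$ data, without symmetry or moment assumptions. Every solution that blows up in finite time is shown to decompose, strongly in $L^1$, into a fixed remainder and finitely many concentrating stationary states. Every blow-up point of mass $8\pi$ obeys the Herrero–Velázquez law, with its exact constant. On the hyperbolic plane we also describe the global solutions of every mass.

## 1. Introduction

Let $X$ be $\mathbb R^2$ (put $\kappa=0$) or the hyperbolic plane $\mathbb H^2$ (put $\kappa=1$), with distance $d$ and area element $dx$. We study
$$u_t=\Delta u-\operatorname{div}(u\nabla c),\qquad \nabla c(x)=\int_X\nabla_xG(x,y)\,u(y)\,dy, \tag{1.1}$$
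where $G=-\frac1{2\pi}\log d$ or $G=-\frac1{2\pi}\log\tanh(d/2)$, respectively.

The problem is locally well posed for $0\le u_0\in L^1$ [MP, W, BC2]. Let $M=\int u_0>0$ and let $T$ be the maximal existence time. By standard parabolic theory the solution has mass $M$, and it is smooth, positive and bounded on compact subintervals of $(0,T)$. If $T<\infty$, it is unbounded as $t\uparrow T$.

Put $s(x,z)=d(x,z)^2/4$ on $\mathbb R^2$ and $s(x,z)=\sinh^2(d(x,z)/2)$ on $\mathbb H^2$. The latter is half the weight introduced in [MP]. The *solitons*
$$U_{\lambda,z}(x)=\frac{8\lambda^2}{(\lambda^2+4s(x,z))^2}$$
have mass $8\pi$. On $\mathbb R^2$ they are stationary solutions.

### Previous results

On $\mathbb R^2$, $T=\infty$ exactly when $M\le8\pi$ [BDP, W]. Herrero and Velázquez [HV] constructed a blow-up solution that concentrates one soliton. Raphaël and Schweyer [RS] proved its radial stability. Collot, Ghoul, Masmoudi and Nguyen [CGMN1] proved nonradial stability and found the exact rate (1.3) below. Mizoguchi [Mi] showed that all *radial* blow-up solutions behave this way; see also [BC2]. There are examples with several blow-up points [BDPM], and examples in which two solitons collide [CGMN2].

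For general nonradial data, blow-up has been described at the level of measures. Dirac masses form [SS], and their weights are multiples of $8\pi$ (Suzuki [Su]; Chen, Li and Wang [CLW]). The paper [CLW] also describes ancient and entire solutions at large scales. Buseghin and Collot [BC1] recently began the study of nonradial soliton resolution, determining the dynamics for $M=8\pi$ and finite second moment.

On $\mathbb H^2$, Maheux and Pierfelice [MP] proved global existence for $M<8\pi$ with a finite exponential moment, and blow-up for $M>8\pi$ when that moment is small. Their results leave open the critical mass and the remaining supercritical data.

### New results

**Theorem 1 (soliton resolution).** *Let $X=\mathbb R^2$ or $\mathbb H^2$, and suppose $T<\infty$. There are a finite nonempty set $\mathcal S\subset X$, integers $N_a\ge1$ for $a\in\mathcal S$, a positive $u^*\in L^1(X)$, and parameters $\lambda_{a,j}(t)$, $x_{a,j}(t)$ such that*
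$$\Big\|u(t)-u^*-\sum_{a\in\mathcal S}\sum_{j=1}^{N_a}U_{\lambda_{a,j}(t),\,x_{a,j}(t)}\Big\|_{L^1}\longrightarrow0\qquad(t\uparrow T). \tag{1.2}$$
*Moreover $\lambda_{a,j}=o(\sqrt{T-t})$, $\ \|u(t)\|_\infty\sim8/\min\lambda_{a,j}^2$, and for some $c_0>0$*
$$d(x_{a,i},x_{a,j})\ge c_0\sqrt{T-t}\quad(i\ne j),\qquad \sum_j\frac{d(x_{a,j},a)^2}{T-t}\to4N_a(N_a-1).$$

**Theorem 2 (universal law).** *At every $a\in\mathcal S$ with $N_a=1$,*
$$\lambda_{a,1}(t)\sim 2e^{-1-\gamma/2}\sqrt{T-t}\;\exp\Big(-\sqrt{\tfrac12|\log(T-t)|}\Big), \tag{1.3}$$
*where $\gamma$ is Euler's constant.*

Since $u^*>0$, we have $8\pi\sum N_a<M$. Hence **every** solution on $\mathbb R^2$ with $8\pi<M\le16\pi$ concentrates exactly one soliton, and
$$\|u(t)\|_\infty\sim 2e^{2+\gamma}\,\frac{e^{\sqrt{2|\log(T-t)|}}}{T-t}.$$
The same holds for every solution on $\mathbb H^2$ with $M\le16\pi$ and $T<\infty$.

**Theorem 3 (Liouville theorem).** *Let $u\ge0$ be a smooth solution on $\mathbb R^2\times(-\infty,t_*)$ with finite mass $M>0$. If $M\le8\pi$ or $t_*=\infty$, then $u$ is a time-independent soliton.*

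**Theorem 4 (global solutions on $\mathbb H^2$).** *Let $X=\mathbb H^2$.*

1. *Suppose $T=\infty$. There are an integer $N$ with $0\le N<M/8\pi$, scales $\lambda_j(t)\to0$, and points $x_j(t)$ whose mutual distances tend to infinity, such that, with $\Omega_t=\bigcup_{j\le N}B(x_j(t),1)$,*
$$\Big\|u(t)-\sum_{j=1}^NU_{\lambda_j(t),x_j(t)}\Big\|_{L^1(\Omega_t)}+\|u(t)\|_{L^\infty(X\setminus\Omega_t)}\to0 .$$
2. *If $M\le8\pi$, then $T=\infty$ and $\|u(t)\|_\infty\to0$.*
3. *For every $M>8\pi$, each of the following occurs for some radial $u_0\in C_c^\infty$ of mass $M$: finite-time blow-up; $T=\infty$ with $N=0$; and $T=\infty$ with $N=1$.*

The hypothesis $N_a=1$ in Theorem 2 cannot be dropped, since the collision in [CGMN2] has a different rate. We do not determine the rates when $N_a\ge2$, nor whether $N\ge2$ occurs in Theorem 4.

### Method

A hole-filling estimate (Lemma 2) gives polynomial tails for ancient solutions. This makes the free energy available and leads to Theorems 3 and 1. The measure-valued limits and the quantization argument follow the ideas of [SS, Su, CLW].

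For Theorem 2 we use the Gaussian-weighted mass, as in Wei [W], and maximize it over its centre, as in the Colding–Minicozzi entropy. The result is convex in the variance and solves a transport equation with an explicit source. This gives a nonlocal equation for $\lambda^2$, akin to the one in [BDPM], without linearizing around a soliton.

## 2. Limit flows

Put $\mu_t=u(t)\,dx/8\pi$, so that a soliton has mass 1. Symmetrization gives, for $\phi\in C_c^\infty$,
$$\frac d{dt}\mu_t(\phi)=\mu_t(\Delta\phi)-2\iint H_\phi\,d\mu_td\mu_t,\qquad H_\phi=-2\pi\big(\nabla\phi(x)\cdot\nabla_xG+\nabla\phi(y)\cdot\nabla_yG\big). \tag{2.1}$$
The kernel $H_\phi(x,y)$ is the mean of the second derivative of $\phi$ along the geodesic from $x$ to $y$, multiplied on $\mathbb H^2$ by $d/\sinh d$. Hence
$$|H_\phi|\le\min\Big(\|\nabla^2\phi\|_\infty,\frac{2\|\nabla\phi\|_\infty}{d(x,y)}\Big),\qquad \Big|\frac d{dt}\mu_t(\phi)\Big|\le C_M\|\nabla^2\phi\|_\infty. \tag{2.2}$$
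Cutoffs at a large radius $R$ have Hessian $O(1/R)$. So $\mu_t$ is tight on bounded time intervals, and has a weak limit $\mu_T$ if $T<\infty$.

*Rescaling at $(x_0,t_0,r)$* means dividing distances by $r$, taking $(t-t_0)/r^2$ as time, and using normal coordinates at $x_0$, while keeping the measure. The result is a solution on the plane of curvature $-\kappa r^2$, and it satisfies (2.1) and (2.2).

A *limit flow* is a vague limit, locally uniform in time, of solutions of bounded mass on planes whose curvatures converge. It is *flat* if the limiting curvature is zero. By (2.2), subsequential limits exist, have constant mass, and are weakly continuous in time. By a diagonal argument, limits of rescalings of a limit flow are limit flows.

Identity (2.1) holds for limit flows at almost every time, provided $H_\phi(x,x)$ is read as some number between the eigenvalues of $\nabla^2\phi(x)$. Indeed, $H_\phi$ is continuous off the diagonal, tends to zero at infinity, and has its limit values at $(x,x)$ between these eigenvalues.

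Fix a smooth, radial, nonincreasing $\chi\ge0$ supported in $B_1\subset\mathbb R^2$, with $\chi=1-|x|^2$ on $B_{1/2}$. Put $\chi_R=\chi(\cdot/R)$.

**Lemma 1.**

(a) *If a flat limit flow has $\mu_0=m\delta_0$, then $\int|x|^2d\mu_t=4m(1-m)t$.*

(b) *A flat limit flow defined for all $t\ge0$ has mass $m\le1$.*

(c) *In any limit flow, an atom at an interior time has mass exactly 1.*

*Proof.* For (a), test with $R^2(1-\chi_R)$, whose Hessian is bounded uniformly in $R$, and let $R\to\infty$.

For (b), the nonnegative function $\psi=m-\mu_t(\chi_R)$ satisfies $R^2\psi'=4m(1-m)+O(\psi)$. If $m>1$ and $R$ is large, then $\psi(0)$ is small and $\psi$ becomes negative in finite time, which is impossible.

For (c), zoom in at the atom and apply (a) for both signs of $t$. ∎

**Lemma 2 (tail estimate).** *Suppose a flat limit flow on $(-\infty,0]$ has mass $m\le1$ and $\mu_0(\overline B_1)\ge\alpha>0$. Then*
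$$1-\mu_0(B_R)\le CR^{-\delta},$$
*where $C,\delta>0$ depend only on $\alpha$. In particular $m=1$.*

*Proof.* For $R,K\ge4$ put
$$q_R=1-\mu_t(\chi_R),\qquad p=\mu_t(B_{R/2}),\qquad D=q_R-q_{KR}\ge0 .$$
The shape of $\chi$ gives
$$1-p\le4q_R,\qquad \mu_t(B_{KR/2}\setminus B_{R/2})\le CD,\qquad q_{KR}\le1-p+D .$$
Apply (2.1) to $R^2\chi_R$. On $B_{R/2}$ this function is quadratic, so pairs in that ball are computed exactly. Terms involving a point of the annulus are $O(D)$. By (2.2), pairs with one point in $B_{R/2}$ and the other outside $B_{KR/2}$ contribute $O(q_{KR}/K)$. Thus, with absolute constants,
$$R^2q_R'=4p(1-p)+O(D+q_{KR}/K).$$
In particular $R^2|q_R'|\le Cq_R$, and the same holds with $KR$ in place of $R$.

By (2.2) applied to $\chi_{R/2}$, we have $p\ge\alpha/2$ on $[-\vartheta R^2,0]$ for some $\vartheta=\vartheta(\alpha)\in(0,1)$. Fix $K=K(\alpha)$ large. On that interval $q_{KR}(t)\ge q_{KR}(0)/2$, and
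$$R^2D'\ge2\alpha(q_{KR}-D)-CD-Cq_{KR}/K\ge\alpha\,q_{KR}-CD .$$
Since $D\ge0$, integration gives $D(0)\ge c\,q_{KR}(0)$ with $c=c(\alpha)>0$. Therefore $q_{KR}(0)\le q_R(0)/(1+c)$ for all $R\ge4$. Iterating proves the lemma. ∎

**Lemma 3 (regularity below $8\pi$).** *Let $u$ be a smooth solution of mass at most $M$ on $[t_0-r^2,t_0]$, on a plane of curvature in $[-r^{-2},0]$. If $\mu_{t_0}(B(x_0,r))\le1-\eta$, then*
$$|\nabla^ku(x_0,t_0)|\le C_{k,\eta,M}\,r^{-2-k}.$$

*Proof.* Take $r=1$. A bound for $u$ on a cylinder, together with the mass bound, bounds $\nabla c$ on smaller cylinders. Interior estimates for $u_t=\Delta u-\nabla c\cdot\nabla u+u^2$ and $-\Delta c=u$ then bound all spatial derivatives. So it suffices to bound $u$ near $(x_0,t_0)$.

By (2.2) there is $\vartheta\le1/2$ such that $\mu_t(B(x_0,1/2))\le1-\eta/2$ for $t\in[t_0-\vartheta^2,t_0]$. We claim that
$$\big(\vartheta-\max\{d(x,x_0),\sqrt{t_0-t}\}\big)_+^2\,u(x,t)$$
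is bounded in terms of $\eta$ and $M$. Otherwise, take a sequence of solutions for which its maximum diverges, and rescale at the maximum points with radius $u^{-1/2}$. The rescaled solutions equal 1 at the origin, and are at most 4 on backward cylinders whose radii tend to infinity. A subsequence converges to a flat limit flow on $(-\infty,0]$ with mass in $(0,1-\eta/2]$. This contradicts Lemma 2. ∎

Call a point $(x,t)$ of a limit flow *regular* if $t$ is not the initial time and $\mu_t\{x\}<1$. Near such a point the convergence is smooth in space. The limiting density solves $f_t=\Delta f-\mathbf b\cdot\nabla f+f^2$ there, with $\mathbf b$ locally bounded. Each time slice has only finitely many nonregular points, so its regular part is connected. The strong maximum principle therefore gives:

**(MP)** *If $f$ vanishes at a regular point, it vanishes at every regular point of that time slice, and in every regular backward cylinder based at that point.*

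## 3. The Liouville theorem

**Proposition 4.** *A nonzero flat limit flow on $(-\infty,t_*)$ of mass at most 1 is independent of time. It equals $\delta_z$ or $U_{\lambda,z}\,dx/8\pi$.*

Together with Lemma 1(b), this proves Theorem 3.

*Proof.* The mass is 1 by Lemma 2. If there is an atom at some time, Lemma 1 shows that the flow is a fixed Dirac mass. Otherwise it is a smooth positive solution $u$ of (1.1).

Let $\overline B(x(t),\lambda(t))$ be a smallest ball of $\mu_t$-mass $1/2$, and put $V^t=\lambda(t)^2u(x(t)+\lambda(t)\,\cdot,t)$. Lemmas 3 and 2 give, uniformly in $t$,
$$\|V^t\|_{C^k}\le C_k,\qquad\int_{|x|>R}V^t\le CR^{-\delta}. \tag{3.1}$$
Consider the free energy and its dissipation,
$$F(V)=\int V\log V+\frac1{4\pi}\iint\log|x-y|\,V(x)V(y),\qquad \mathcal D(V)=\int V|\nabla\log V-\nabla c_V|^2 .$$
At mass $8\pi$, $F$ is invariant under translations and dilations. The densities satisfying (3.1) form a compact subset of $L^1$ on which $F$ is finite and continuous.

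On compact time intervals, $u$ and $\nabla c$ are bounded and $u$ has a bounded moment of order $\delta/2$. This justifies the usual identity $\frac d{dt}F(u)=-\mathcal D(u)$ in integrated form, because inserting cutoffs $\chi_R$ produces boundary terms of size $O(R^{-1}\log R)$. Since $F(u(t))$ is bounded, for $t_0<t_*$ we get
$$\int_{-\infty}^{t_0}\lambda(t)^{-2}\,\mathcal D(V^t)\,dt<\infty .$$

By (2.2), $\lambda(t)^2\le C(1+|t|)$ for $t\le t_0$. Hence $\mathcal D(V^{t_n})\to0$ along some sequence $t_n\to-\infty$. A subsequential limit $V$ has mass $8\pi$ and satisfies $\nabla V=V\nabla c_V$. So $V>0$ and $-\Delta\log V=V$.

By Chen and Li [ChL], the finite-mass solutions of this equation are the solitons. By the sharp logarithmic Hardy–Littlewood–Sobolev inequality [CaL], the solitons are exactly the minimizers of $F$ at mass $8\pi$. Thus $F(u(t))\le\lim F(V^{t_n})=\min F$ for every $t$. Each $u(t)$ is therefore a soliton, and $u_t=0$. ∎

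**Lemma 5.** *Suppose solutions $u_n$ converge to a limit flow with an atom at $(y,t)$, where $t$ is an interior time. Then there are $x_n\to y$ and $\lambda_n\to0$ such that the rescalings of $u_n$ at $(x_n,t,\lambda_n)$ converge to $U_{1,0}$, locally smoothly in space.*

*Proof.* Take a closed ball about $y$ that contains no other atom. Among the balls centred in it, let $\overline B(x_n,\lambda_n)$ be a smallest one of $\mu^n_t$-mass $1/2$. Then $\lambda_n\to0$ and $x_n\to y$.

Any subsequential limit of the rescalings is flat and defined for all times, so its mass is at most 1. At time zero it gives mass at least $1/2$ to $\overline B_1$, and at most $1/2$ to every open unit ball. By Proposition 4 it is $U_{1,0}$. Lemma 3 gives smooth convergence. ∎

## 4. Proof of Theorem 1

Let $\mathcal S=\{a:\mu_T\{a\}\ge1\}$ and $N_a=\mu_T\{a\}$. By Lemma 3 and tightness, $u$ stays bounded as $t\uparrow T$ outside any neighbourhood of $\mathcal S$. Thus $\mathcal S$ is finite and nonempty. Off $\mathcal S$, $u(t)$ converges locally smoothly to a function $u^*$, which is positive by the strong maximum principle. Also $M=\int u^*+8\pi\sum N_a$.

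Let $t_n\uparrow T$ and $a\in\mathcal S$. Rescale at $(a,T,\sqrt{T-t_n})$. A subsequence converges to a flat limit flow $\nu$ on $(-\infty,0]$ with $\nu_0=N_a\delta_0$. By Lemma 1(a),
$$\int|x|^2d\nu_t=4N_a(N_a-1)|t| .$$
So all points with $|x|^2>4N_a(N_a-1)|t|$ are regular. The regular density vanishes at time 0. By (MP) it vanishes at distant points at every earlier time, and hence at all regular points. By Lemma 1(c), $\nu_{-1}$ is a sum of distinct unit atoms. In particular $N_a$ is an integer.

Apply Lemma 5 at each of these atoms, for each $a$. We obtain solitons with scales $o(\sqrt{T-t_n})$, whose centres have the separation and second moment stated in the theorem.

For fixed $K$, the balls $B(x_{a,j},K\lambda_{a,j})$ are eventually disjoint from each other and from any fixed compact subset of $X\setminus\mathcal S$. On each ball, $u(t_n)$ is asymptotic in $L^1$ to its soliton. On the compact set it tends to $u^*$. Letting $K$ and the compact set grow, these pieces exhaust the mass $M$. This proves (1.2) along the subsequence.

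If $x$ lies outside all these balls and $K$ is large, then $B(x,\frac K2\min\lambda_{a,j})$ eventually has $\mu_{t_n}$-mass less than $1/2$. Lemma 3 gives $u(x,t_n)\le C(K\min\lambda_{a,j})^{-2}$. With the smooth convergence inside the balls, this gives the asymptotics of $\|u(t_n)\|_\infty$.

Finally, for each $t$ choose parameters that minimize the norm in (1.2) up to an error $T-t$. Since $(t_n)$ was arbitrary, this norm tends to zero. Along each subsequence above, every separated soliton must be matched by a different one of the chosen solitons. So after relabelling, the ratios of corresponding scales tend to 1 and the centres differ by $o(\lambda_{a,j})$. All the assertions therefore hold as $t\uparrow T$. ∎

## 5. Proof of Theorem 2

Shift time so that $T=0$. Let $N_a=1$, let $\lambda(t)$ and $x(t)$ be the parameters at $a$, and put $\ell=\lambda^2/4=o(|t|)$.

A positive measurable function $f$ is *slowly varying* at 0 if $f(Kr)/f(r)\to1$ as $r\to0$ for every $K>0$. We use two standard facts [BGT]. The convergence is locally uniform in $K$. Also, for each $\eta>0$, $f(p)/f(r)\le C_\eta\max(p/r,r/p)^\eta$ for small $p$ and $r$.

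### 5.1. The Gaussian mass

Fix a closed ball $B_*$ centred at $a$ that contains no other point of $\mathcal S$. For $0<\sigma\le1$ define
$$\Theta(z,\sigma,t)=\int e^{-s(x,z)/\sigma}d\mu_t(x),\qquad\theta(\sigma,t)=\max_{z\in B_*}\Theta-1,\qquad E=-W=\sigma\theta .$$
The function $\theta$ is nondecreasing in $\sigma$ and locally Lipschitz up to $t=0$. Since $\partial_\sigma^2(\sigma e^{-s/\sigma})=s^2\sigma^{-3}e^{-s/\sigma}$, the function $E$ is **convex in $\sigma$**, and $E(0+,t)=0$.

Write
$$s_x=s(x,z),\quad s_{xy}=s(x,y),\quad\rho_x=\sqrt{s_x/\sigma},\quad g_x=e^{-\rho_x^2},\quad S=\sigma\partial_\sigma\Theta=\int\rho^2g\,d\mu_t .$$
We have $|\nabla s|^2=s(1+\kappa s)$ and $\nabla^2s=(\frac12+\kappa s)\,\mathrm{Id}$. The law of cosines gives
$$j(x,y):=-4\pi\nabla s_x\cdot\nabla_xG=\frac J2+\frac{s_x-s_y}{2s_{xy}},\qquad J=\frac{1+\kappa(s_x+s_y)}{1+\kappa s_{xy}} .$$
Put $k=-2\sigma H_g=g_x\,j(x,y)+g_y\,j(y,x)$. This kernel is bounded, by (2.2). Identity (2.1) becomes
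$$\sigma(\partial_t-\partial_\sigma)\Theta=\Theta(\Theta-1)+Q, \tag{5.1}$$
$$Q=\iint(k-g_xg_y)\,d\mu_td\mu_t+\kappa\sigma\int(\rho^4-2\rho^2)g\,d\mu_t .$$

For the rest of this section, $z=z(\sigma,t)$ is a measurably chosen maximizer. Along any line in the $(\sigma,t)$-plane, the derivative of $\theta$ equals almost everywhere that of $\Theta$ with $z$ frozen. Also $S+\theta$ is a subgradient of $E(\cdot,t)$. With the bounded function $P=\theta^2+Q$, we obtain
$$(\partial_t-\partial_\sigma)E=P,\qquad W(\sigma,t)=\int_0^\sigma P(\sigma',t+\sigma-\sigma')\,d\sigma'\quad(\sigma\le|t|). \tag{5.2}$$

The *outer regime* is the limit $t\uparrow0$, $\sigma\to0$, $\sigma/\ell(t)\to\infty$. In this regime Theorem 1 gives $\theta\to0$ and $d(z,x(t))=o(\sqrt\sigma)$. In particular $z$ is an interior maximum, so
$$\int g_x\,\mathbf x\,d\mu_t=0,\qquad\text{where }\ \mathbf x=-2\nabla_zs(x,z),\quad|\mathbf x|=2\sqrt{s_x(1+\kappa s_x)} . \tag{5.3}$$

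Put $\mathbf n(y)=1_{\{\rho_y>1\}}\,\mathbf y/|\mathbf y|^2$. By (5.3), we may replace $k-g_xg_y$ in $Q$ by
$$\tilde k=k-g_xg_y+g_x\,\mathbf x\cdot\mathbf n(y)+g_y\,\mathbf y\cdot\mathbf n(x).$$
For $\rho_x\le\rho_y$ we claim that
$$|\tilde k|\le C\begin{cases}\rho_x\rho_y,&\rho_y\le1,\\[2pt] \min(\rho_x,1)\,\rho_y^2g_y+\rho_x^2g_x\big(\rho_y^{-2}+\sigma+1_{\{\rho_y\le2\rho_x\}}\big)+e^{-1/(2\sigma)},&\rho_y>1.\end{cases} \tag{5.4}$$

If $s_x>1$, the formula for $k$ gives $\tilde k=O(e^{-1/(2\sigma)})$. If $s_x\le1$, we use
$$k-g_xg_y=g_y(J-g_x)+(g_x-g_y)\,j(x,y),\qquad|J-1|\le C\sqrt{s_xs_y},\qquad|j(x,y)|\le\frac{C\sqrt{s_x}}{d(x,y)} .$$
When $s_y\le4$ we also have $g_x-g_y\le Cg_x\sqrt{s_y}\,d(x,y)/\sigma$. This proves (5.4) when $\rho_y\le1$ or $\rho_y\le2\rho_x$. In the remaining case, expansion in $x$ about $z$ gives
$$j(x,y)=-\mathbf x\cdot\mathbf y/|\mathbf y|^2+O\big(s_x/\min(s_y,1)\big).$$
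Hence $g_x(j+\mathbf x\cdot\mathbf n(y))$ is bounded by the middle term of (5.4). The rest, $g_y(J-g_x-j+\mathbf y\cdot\mathbf n(x))$, is bounded by the first term.

**Lemma 6.** *In the outer regime, $Q=o(S)$ and $d(z,x(t))^2=o(\sigma S)$.*

*Proof.* Since $u^*>0$, for each fixed $s_0>0$ we have $S\ge c(s_0)e^{-s_0/(2\sigma)}$. So the region $s_x>s_0$ contributes $o(S)$ to every integral $\int\rho^ng\,d\mu_t$. Along any sequence we may let $s_0\to0$ so slowly that this remains true. By (1.2),
$$\int_{s_x\le4s_0}\min(\rho,1)\,d\mu_t\to0,\qquad\int_{\rho>1}\rho^{-2}d\mu_t\to0 .$$
Hence the second line of (5.4) and the curvature term contribute $o(S)$ to $Q$. It remains to estimate $z$ and to show that $\int\rho g\,d\mu_t=o(\sqrt S)$.

Let $\mathcal B=B(x(t),K\lambda)$ with $K$ large and fixed. On $\mathcal B$ we have $g\to1$, and the variance of the soliton there is at least $c\lambda^2\log K$. Since $K$ is arbitrary, $\lambda^2=o(\sigma S)$.

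The integral of $g$ outside $\mathcal B$ tends to $(1+K^2)^{-1}$. By Cauchy–Schwarz,
$$\int_{X\setminus\mathcal B}\big(\rho+|\mathbf x|/\sqrt\sigma\big)g\,d\mu_t\le CK^{-1}\sqrt S .$$
Now (5.3) gives $d(z,x(t))\le CK\lambda+CK^{-1}\sqrt{\sigma S}$. The same bound follows for $\sqrt\sigma\int\rho g\,d\mu_t$. Let $K\to\infty$. ∎

Consequently, along a line $d\sigma/dt=-v$ in the outer regime,
$$\sigma\frac{d\theta}{dt}=\theta(1+\theta)+\big(1-v+o(1)\big)S. \tag{5.5}$$

### 5.2. Slow variation

Put $A(\sigma)=\theta(\sigma,0)$. This function is nondecreasing and tends to 0 as $\sigma\to0$. It is positive because $u^*>0$.

**Lemma 7.** *The function $A$ is slowly varying at 0. For $\sigma/|t|$ in compact subsets of $(0,\infty)$,*
$$E(\sigma,t)=A(|t|)\,\big(\sigma+t+o(|t|)\big).$$

*Proof. Step 1: signs.* Fix a small $\eta>0$. By (5.5), along lines with $v=1-\eta$, the function $\theta$ increases strictly once it is nonnegative. Along lines with $v=1+\eta$, it stays nonpositive once it is nonpositive. Follow these lines to $t=0$, using $A>0$ and the fact that $\theta\to0$ on the line $\sigma=(1-\eta)|t|$. For small $\sigma$ and $|t|$ we get
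$$\begin{aligned}&\theta<0&&\text{if }\sigma\le(1-\eta)|t|,\\ &\theta>0&&\text{if }\sigma>(1+\eta)|t|,\\ &\theta\le A\big(\sigma-(1-\eta)|t|\big)&&\text{if }\sigma>(1-\eta)|t|.\end{aligned} \tag{5.6}$$

*Step 2: $A(\sigma)=\sigma^{o(1)}$.* On the line $\sigma=|t|/2$, convexity and (5.6) give $S+\theta\le|\theta|/(1-2\eta)$. So $S\le(2+o(1))|\theta|$ there, and (5.5) yields $\sigma\,d\theta/dt\le o(|\theta|)$. Hence $|\theta(|t|/2,t)|=|t|^{o(1)}$.

Since $E(5|t|/4,t)>0$, convexity gives $E(2|t|,t)\ge|E(|t|/2,t)|$. Finally $A(2|t|)\ge\theta(2|t|,t)$ by (5.6).

*Step 3: limits.* Suppose $\sigma_n\to0$ and $A(4\sigma_n)\le2A(\sigma_n)$. On $\{\sigma>0,\ t\le0,\ \sigma+t<4\}$ put
$$E_n(\sigma,t)=\frac{E(\sigma_n\sigma,\sigma_nt)}{\sigma_nA(\sigma_n)} .$$
By (5.6), on compact subsets we eventually have $E_n\le2\sigma$, and $E_n(|t|+1,t)>0$. Convexity then bounds $E_n$ and $\partial_\sigma E_n$ locally. By Lemma 6, $(\partial_t-\partial_\sigma)E_n\to0$. So a subsequence converges locally uniformly to $\Phi(\sigma+t)$, where $\Phi$ is convex on $(-\infty,4)$ and $\Phi(0)=0$.

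For $t<0$, replacing the maximizer $z$ by $x(t)$ changes $E$ by $O(d(z,x(t))^2)=o(\sigma S)$. This does not change the limit. With a fixed centre, $\sigma^3\partial_\sigma^2E=\int s^2e^{-s/\sigma}d\mu_t$ is nondecreasing in $\sigma$. Therefore, for every $t<0$,
$$3\Phi''(h)+(h-t)\Phi'''(h)\ge0\quad\text{in distributions on }(t,4).$$
Letting $t\to-\infty$ gives $\Phi'''\ge0$. It follows that
$$\lim_n\frac{A(h\sigma_n)}{A(\sigma_n)}=\frac{\Phi(h)}h=\int_0^1\Phi'(hp)\,dp$$
is convex in $h\in(0,4)$.

*Step 4: iteration.* Put $R(\sigma)=A(2\sigma)/A(\sigma)-1$. Apply the convexity in Step 3 at $h=\frac12,1,2$. Whenever $R(\sigma)\le1/4$ and $R(2\sigma)\le1/4$, it gives
$$R(\sigma/2)\le\frac{R(\sigma)}{2-R(\sigma)}+o(1)\le\tfrac47R(\sigma)+o(1)\qquad(\sigma\to0).$$
By Step 2, the hypothesis holds for arbitrarily small $\sigma$. Starting from such a value, induction gives $R(2^{-i}\sigma)\to0$. Since $A$ is monotone, it is slowly varying.

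Step 3 now applies to every sequence $\sigma_n\to0$, and $\Phi(h)=h$ on $(0,4)$. As $\Phi''$ is nonnegative and nondecreasing, $\Phi(h)=h$ everywhere. ∎

The *neck regime* is the limit $t\uparrow0$ with $\ell(t)\ll\sigma\ll|t|$.

**Lemma 8.** *In the neck regime, locally uniformly in $\sigma'>0$ and $t'\in\mathbb R$,*
$$\ell(t+\sigma t')\ll\sigma,\qquad W(\sigma\sigma',t+\sigma t')/W(\sigma,t)\to1 .$$
*Moreover $\ell=|t|^{1+o(1)}$, and for every small $\eta>0$ and all small $|t|$,*
$$|\theta|+S\le C_\eta\,\frac{\ell}{\min(\sigma,|t|)}\Big(\frac\sigma\ell\Big)^\eta\qquad(\ell\le\sigma\le1). \tag{5.7}$$

*Proof.* Any limit of the rescalings at $(x(t),t,\sqrt\sigma)$ equals $\delta_0$ at time zero. By Lemma 1(a) it equals $\delta_0$ at all times. With (1.2), this gives the first assertion.

The function $W(\cdot,t)$ is positive and concave on $(0,|t|/2)$. So for $\sigma\le|t|/4$ we have $|\partial_\sigma W|\le W/\sigma$ and $S\le2W/\sigma$. In the neck, Lemma 6 then gives $P=o(W/\sigma)$. The logarithms of the displayed ratios are therefore locally uniformly Lipschitz. Every limit of the ratios is a positive concave function of $\sigma'+t'$ on all of $\mathbb R$, and hence is the constant 1.

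Thus, for some $K=K(\eta)$, we have $W(2\sigma,t)\le2^\eta W(\sigma,t)$ whenever $K\ell\le\sigma\le|t|/K$. Since $W\le\sigma$, this proves (5.7) for $\sigma\le|t|/K$. Lemma 7 then gives $A(|t|)\le C(\ell/|t|)^{1-\eta}$, so $\ell=|t|^{1+o(1)}$. Lemma 7 and convexity also give (5.7) up to $\sigma=2|t|$.

For small $\sigma\ge2|t|$, convexity and (5.6) give $|\theta|+S\le2A(2\sigma)\le CA(|t|)(\sigma/|t|)^\eta$. For $\sigma$ bounded away from zero the last expression is bounded below, so (5.7) is trivial there. ∎

### 5.3. The source term

Put $b(t)=|t|\,P(|t|,t)$.

**Lemma 9.** *As $t\uparrow0$ we have $b\sim\ell$. For $0<\sigma\le|t|$,*
$$|P(\sigma,t)-b/\sigma|\le C(b/\sigma)^{6/5}, \tag{5.8}$$
$$\int_0^\sigma P(\sigma',t)\,d\sigma'=b\Big(\log\frac\sigma b-\gamma+o(1)\Big)\qquad(t\uparrow0,\ \sigma/b\to\infty). \tag{5.9}$$

*Proof.* Fix $\eta=1/100$. Let $\sigma\le|t|$, and suppose $\varepsilon=\ell/\sigma$ is small. Since $\ell=|t|^{1+o(1)}$, we have $\sigma\le\varepsilon^{10}$ for small $|t|$.

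*Tails.* When $(\sigma',t)$ is in the outer regime, the annulus $\sigma'\le s(x,x(t))\le4\sigma'$ has mass at most $CS(\sigma',t)$. For the other values $\sigma'\ge\ell$, the right side of (5.7) is bounded below. Hence, with $\rho$ measured from $x(t)$,
$$\mu_t\{r\le\rho\le2r\}\le C\varepsilon^{1-\eta}r^{2\eta}\max(r^{-2},1)\qquad(r\ge\sqrt\varepsilon). \tag{5.10}$$
For $r\ge1$, the same bound holds with $\rho$ measured from $z=z(\sigma,t)$.

*Centres.* Let $\sigma'\in[\sigma/2,\sigma]$ and $z'=z(\sigma',t)$. By (5.3), (5.7) and (5.10),
$$\sigma'|\nabla_z\Theta(z,\sigma',t)|\le\int\rho^2g\,|\mathbf x|\,d\mu_t\le C\sqrt\sigma\,\varepsilon^{1-\eta}.$$
At scale $\sqrt\sigma$ the measure is close to a unit Dirac mass. So the Hessian of $\Theta(\cdot,\sigma',t)$ is at most $-1/(4\sigma)$ on the segment from $z$ to $z'$. It follows that
$$d(z,z')\le C\sqrt\sigma\,\varepsilon^{1-\eta}\le C\lambda\varepsilon^{1/2-\eta}. \tag{5.11}$$
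Summing over dyadic scales, starting from a large fixed multiple of $\ell$, gives $d(z,x(t))\le C\lambda$. So all of (5.10) holds with $\rho$ measured from $z$.

*Expansion of $P$.* Let $\mathcal B=B(x(t),\lambda\varepsilon^{-1/4})$. By (5.10),
$$\int_{\rho\le1}\rho\,d\mu_t\le C\varepsilon^{1/2},\qquad\int_{\{\rho\le1\}\setminus\mathcal B}\rho\,d\mu_t\le C\varepsilon^{3/4-\eta}.$$
The second line of (5.4), the curvature term, and $\theta^2$ contribute $O(\varepsilon^{3/2-\eta})$ to $P$. The remaining pairs outside $\mathcal B\times\mathcal B$ contribute $O(\varepsilon^{5/4-\eta})$. On $\mathcal B\times\mathcal B$, Taylor expansion gives
$$\tilde k=\frac{\Psi_z}\sigma+O\big(\varepsilon^{1/2}(\rho_x^2+\rho_y^2)\big),\qquad\Psi_z=\frac{s_x+s_y}2-\frac{(s_x-s_y)^2}{2s_{xy}} .$$
Therefore
$$\sigma P(\sigma,t)=\iint_{\mathcal B\times\mathcal B}\Psi_z\,d\mu_td\mu_t+O(\ell\varepsilon^{1/5}).$$
The same formula holds for $\sigma'$ and $z'$, with the same ball $\mathcal B$. Since $|\nabla_z\Psi_z|\le C(\sqrt{s_x}+\sqrt{s_y})$, estimate (5.11) shows that the two integrals differ by $O(\ell\varepsilon^{1/2-\eta})$. Summing over dyadic scales from $\sigma$ to $|t|$ yields
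$$|\sigma P(\sigma,t)-b|\le C\ell\,(\ell/\sigma)^{1/5}. \tag{5.12}$$

*Matching with the soliton.* For the Euclidean soliton the maximizer is its centre, and $W=\ell\,w(\sigma/\ell)$, where
$$w(K)=\int_0^\infty\frac{e^{-s/K}}{1+s}\,ds=\log K-\gamma+o(1),\qquad Kw'(K)\to1\qquad(K\to\infty).$$
The soliton is stationary, so its source is $P=w'(\sigma/\ell)$. For our solution, convergence to the soliton therefore gives, locally uniformly in $K>0$,
$$W(K\ell,t)/\ell\to w(K),\qquad P(K\ell,t)\to w'(K).$$
Put $\sigma=K\ell$ in (5.12), and let $t\uparrow0$ and then $K\to\infty$. This gives $b\sim\ell$. Now (5.8) follows from (5.12) and the boundedness of $P$. Splitting the integral at $K\ell$ gives (5.9). ∎

### 5.4. The scale does not oscillate

**Lemma 10.** *We have $b(t)\sim|t|\,A(|t|)/\log(1/A(|t|))$. In particular, $b(t)/|t|$ is a slowly varying function of $|t|$.*

*Proof.* Concavity and positivity give
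$$W(\sigma',t)\le(1+4\sigma/|t|)\,W(\sigma,t)\qquad(\sigma'\le\sigma\le|t|/4). \tag{5.13}$$
With (5.7), this shows that $cb\le W\le C_\eta b(\sigma/b)^\eta$ in the neck. Put $L=\log(\sigma/W)$. In the neck, $L\sim\log(\sigma/b)\to\infty$ and $\log(W/b)=o(L)$.

Fix $t$ and a large $K$. For $Kb(t)\le\sigma\le|t|/K$ define
$$Y(\sigma)=W(\sigma,t-\sigma),\qquad Z(\sigma)=\int_0^\sigma W(\sigma',t-\sigma)\,d\sigma',\qquad\zeta=\log(Z/Y^2).$$
In the next two formulas, $b$, $W$ and $L$ are evaluated at $(\sigma,t-\sigma)$. By Lemma 8 this point lies in the neck, $Z\sim\sigma Y$, and $\zeta=L+o(1)$. From (5.2) and Lemma 9,
$$Y'=P(\sigma,t-\sigma)>0,\qquad Z'=\int_0^\sigma P(\sigma',t-\sigma)\,d\sigma'=\sigma Y'\big(L+\log(W/b)+O(1)\big).$$
Consequently
$$(\log\zeta)'=(1+O(\omega))(\log Y)',\qquad\omega=\frac{1+|\log(W/b)|}L+\Big|\frac Z{\sigma Y}-1\Big| . \tag{5.14}$$
At $\sigma=Kb(t)$, Lemma 8 and the asymptotics of $w$ show that $Y/(b(t)\zeta)\to1$ as $t\uparrow0$ and then $K\to\infty$.

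We integrate (5.14) twice. The first time we use only $\omega=o(1)$, together with $W(\sigma,t)\sim Y(\sigma)$. For some fixed $K_0$ and all small $|t|$, this gives
$$cL^{3/4}\le W/b\le CL^2\qquad\text{at all }(\sigma,t)\text{ with }K_0b(t)\le\sigma\le|t|/K_0 . \tag{5.15}$$
In this region $0\le P\le CL^{-3/4}W/\sigma$. We may also assume $P\le W/\sigma$. Hence both $W$ and $L$ increase backwards in time along the lines $\sigma+t=\text{const}$.

Now let $(\sigma,t)$ be in the neck, with $L=L(\sigma,t)$. Let $\sigma/L\le\sigma'\le\sigma$ and $h=\min(L\sigma,|t|/(2K_0))$. By Lemma 8, the lines through $(\sigma,t)$ and $(\sigma',t)$ stay in the region (5.15) back to time $t-h$. Also $L(\sigma',t)\ge L/2$. Using concavity in the middle step,
$$W(\sigma,t)\le W(\sigma+h,t-h)\le\Big(1+\frac\sigma h\Big)W(\sigma'+h,t-h)\le\Big(1+\frac\sigma h\Big)(1+L^2)^{CL^{-3/4}}\,W(\sigma',t).$$
Together with (5.13) and (5.15), this improves the error in (5.14) to
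$$\omega\le C\big(\zeta^{-1/2}+\sigma/|t|\big).$$

We have $0<(\log\zeta)'\le2/\sigma$. Hence
$$\int\omega\,d\log\zeta\le C\big((\log K)^{-1/2}+K^{-1}\big).$$
So $Y/(b(t)\zeta)$ also tends to 1 at $\sigma=|t|/K$, in the same double limit. At that point Lemma 7 gives $Y\sim|t|A(|t|)$ and $\zeta\sim\log(1/A(|t|))$. ∎

### 5.5. The law

Define
$$\beta(r)=\frac{b(-r)}r,\qquad\bar\beta(r)=\frac2{r^2}\int_0^rp\,\beta(p)\,dp .$$
Both functions are slowly varying and tend to 0, and $\bar\beta\sim\beta$. Take $r_0$ small, put $\beta_0=\bar\beta(r_0)$, and let
$$\beta_0^{1/10}r_0\le r\le\beta_0^{1/20}r_0 . \tag{5.16}$$
Then $\beta=\beta_0^{1+o(1)}$ on $[r,r_0]$. By (5.2) and Fubini's theorem,
$$\frac2{r^2}\int_0^r\big[W(r_0-h,-r_0)-W(r_0,-r_0)\big]dh=\frac2{r^2}\int_0^{r_0}\Big[\int_{(p-r)_+}^pP(\sigma,-p)\,d\sigma-r\beta(p)\Big]dp .$$

*The left side.* Freeze the centre at $z(r_0,-r_0)$. By (5.11), with $\eta=1/100$, this changes $W$ by $O(r_0\beta_0^{2-2\eta})$. By (5.10), the frozen function has second derivative $O(\beta_0^{1-\eta}/r_0)$ in $\sigma$. So the left side equals a number depending only on $r_0$, up to an error
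$$O\big(\beta_0^{1-\eta}\,r/r_0+\beta_0^{2-2\eta}\,r_0/r\big)=o(\beta(r)).$$

*The right side, $p<r$.* Slow variation gives $\int_0^rp\,\beta(p)\log(\beta(p)/\bar\beta(r))\,dp=o(r^2\beta(r))$. By (5.9), this part equals
$$\bar\beta(r)\Big(\log\frac1{\bar\beta(r)}-\gamma-2+o(1)\Big).$$

*The right side, $p>r$.* By (5.8), replacing $P$ by $b/\sigma$ costs $\beta_0^{6/5-o(1)}r_0/r=o(\beta(r))$. We are left with
$$\frac2{r^2}\int_r^{r_0}\beta(p)\Big[p\log\frac p{p-r}-r\Big]dp=\int_r^{r_0}\beta(p)\frac{dp}p+\Big(\frac32+o(1)\Big)\beta(r).$$
Here we used slow variation and
$$\int_1^\infty\Big[p\log\frac p{p-1}-1-\frac1{2p}\Big]dp=\sum_{n\ge3}\frac1{n(n-2)}=\frac34 .$$

Finally, $\beta=\bar\beta+p\bar\beta'/2$. Combining these formulas, we get, uniformly on the range (5.16),
$$\bar\beta(r)\Big(\log\frac1{\bar\beta(r)}-\gamma-1+o(1)\Big)+\int_r^{r_0}\bar\beta(p)\frac{dp}p=\text{const}(r_0).$$

Put $q(\tau)=-\log\bar\beta(e^{-\tau})$, so that $q\to\infty$ and $q'\to0$. For large $\tau$ put $\tau^+=\tau+q(\tau)/30$. The interval $[\tau,\tau^+]$ corresponds to part of a range (5.16). Hence, for $\tau\le\tau_1\le\tau_2\le\tau^+$ and $q_i=q(\tau_i)$,
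$$e^{-q_1}\big(q_1-\gamma-1+o(1)\big)=e^{-q_2}\big(q_2-\gamma-1+o(1)\big)+\int_{\tau_1}^{\tau_2}e^{-q}. \tag{5.17}$$
Since $q_1\sim q_2$, this gives $e^{-q_1}\ge(1-o(1))e^{-q_2}$. Inserting that bound in the integral gives
$$e^{-q(\tau)}\ge\big(\tfrac{31}{30}-o(1)\big)e^{-q(\tau^+)} .$$
So when (5.17) is summed over the successive intervals with endpoints $\tau,\tau^+,\tau^{++},\dots$, the errors are dominated by a geometric series. We obtain
$$\int_\tau^\infty e^{-q}=e^{-q(\tau)}\big(q(\tau)-\gamma-1+o(1)\big).$$

Write the left side as $e^{-\xi(\tau)}$. Then $q=\xi+\log\xi+o(1)$ and
$$\big(\xi+\log\xi-\gamma-1+o(1)\big)\,\xi'=1 .$$
Integration gives $\tau=\frac12\xi^2+\xi\log\xi-(\gamma+2)\xi+o(\xi)$. Taking square roots,
$$q(\tau)=\sqrt{2\tau}+\gamma+2+o(1).$$
Since $\lambda^2\sim4b\sim4|t|e^{-q(\tau)}$ with $\tau=\log(1/|t|)$, this is (1.3). ∎

## 6. Proof of Theorem 4

### Escaping mass

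Let $X=\mathbb H^2$ and $T=\infty$. For $t_0>0$ and a set $\Omega$ of area $\Lambda$, solve
$$v_t=\Delta v-\nabla c\cdot\nabla v,\qquad v(t_0)=1_\Omega .$$
The density $u$ is a supersolution of this linear equation. Since $-\Delta c=u\ge0$, for $p>1$ we have
$$\frac d{dt}\int v^p\le-\frac{4(p-1)}p\int|\nabla v^{p/2}|^2,\qquad\frac d{dt}\int v=-\int uv\ge-M\|v\|_\infty .$$
The spectral gap $1/4$ of $\mathbb H^2$ gives $\|v(t_0+t)\|_2\le e^{-t/4}\sqrt\Lambda$. The usual Nash–Moser iteration, based on $\|f\|_2^2\le C\|\nabla f\|_2\|f\|_1$, then gives
$$\|v(t_0+t)\|_\infty\le Ct^{-1/2}e^{-t/8}\sqrt\Lambda$$
with an absolute constant. Thus $\int v\ge\Lambda-CM\sqrt\Lambda$. Fix $\Lambda=\Lambda(M)$ so large that
$$\int v(t)\ge\Lambda/2\quad\text{for all }t\ge t_0,\qquad\text{while }\ \|v(t)\|_\infty\to0. \tag{6.1}$$

We claim that for every $\delta>0$,
$$\operatorname{area}\{u(t)>\delta\}\le\Lambda\quad\text{for all large }t. \tag{6.2}$$
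Otherwise, start solutions $v_i$ at times $t_1<t_2<\cdots$ from subsets of $\{u(t_i)>\delta\}$ of area $\Lambda$. Choose each $t_n$ so late that $\sum_{i<n}v_i(t_n)\le1$. By induction and comparison, $\frac\delta2\sum_{i\le n}v_i\le u$ after time $t_n$. Then $n\delta\Lambda/4\le M$ for every $n$, which is impossible.

### Parts 1 and 2

Consider a limit flow obtained by recentring at $(x_n,t_n)$, with $t_n\to\infty$ and no change of scale. By (6.2), its regular density is positive only on a set of finite area at each time. By (MP) it vanishes. So, by Lemma 1(c), the flow consists of finitely many distinct unit atoms $y_i(t)$, which move continuously.

Test (2.1) with $s(\cdot,z)$, cut off far from the atoms. Its Hessian is scalar, so the diagonal terms cancel the Laplacian:
$$\frac d{dt}\sum_is(y_i,z)=-\sum_{i\ne j}\frac{1+s(y_i,z)+s(y_j,z)}{1+s(y_i,y_j)} .$$
The atoms therefore stay in a bounded set for $t\ge0$. If there were two or more, the right side would stay below a negative constant, which is impossible. So every such limit is zero or a single stationary unit atom. Away from that atom, the convergence to zero is locally uniform.

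For large $t$, take a maximal 1-separated subset of $\{u(t)\ge1\}$. The preceding paragraph shows that, as $t\to\infty$:

- mass $8\pi+o(1)$ concentrates at each of its points;
- the mutual distances of these points tend to infinity;
- $u(t)$ tends to zero uniformly outside balls of any fixed radius around them;
- the number of points is the same at all times in $[t,t+1]$.

So this number is eventually a constant $N$. Lemma 5 and the mass count of Section 4 give the decomposition in part 1.

Since $u>0$, some positive multiple of a function $v$ as in (6.1) lies below $u$. Its mass ends up outside $\Omega_t$, so $8\pi N<M$. This completes part 1. Part 2 follows, because by Theorem 1 finite-time blow-up also requires $M>8\pi$.

### Part 3

Consider the convex set of nonnegative data in $C_c^\infty$ that are radial about a point $o$ and have mass $M>8\pi$. Give it the $L^1\cap L^\infty$ topology.

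*Decay.* The Sobolev inequality $\|f\|_4\le C\|\nabla f\|_2$ on $\mathbb H^2$ gives
$$\frac d{dt}\|u\|_2^2=-2\|\nabla u\|_2^2+\int u^3\le-(2-C\|u\|_2)\|\nabla u\|_2^2 .$$
If $\|u(t)\|_2<1/C$ at some time, the $L^2$ norm stays bounded and no soliton can concentrate. Then $T=\infty$ and $N=0$. The converse is clear.

*Blow-up.* Put $\Theta(t)=\Theta(o,\frac12,t)$. For radial measures, Gauss's law gives $\iint k=\iint\min(g_x,g_y)\ge\Theta^2$. So $Q\ge-S$ in (5.1), and
$$\Theta'\ge2\Theta(\Theta-1).$$
As $\Theta\le M/8\pi$, the condition $\Theta(t)>1$ at some time forces $T<\infty$. Conversely, if a radial solution blows up, then $\mathcal S=\{o\}$, and $u^*>0$ gives $\Theta(t)>1$ for $t$ near $T$.

By continuous dependence, these two criteria define disjoint open sets of data. Sufficiently spread data lie in the first, and sufficiently concentrated data lie in the second. By connectedness, some datum lies in neither. Its solution is global with $N\ge1$. A radial function can concentrate only at $o$, so $N=1$. ∎
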